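\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\VV}{\mathcal V}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\bk}{\mathbf k}
\newcommand{\bPsi}{\boldsymbol\Psi}
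\newcommand{\dt}{\partial_t}
\newcommand{\ka}{\kappa}
\newcommand{\La}{\Lambda}
\newcommand{\les}{\lesssim}
\newcommand{\lap}{\lessapprox}
\newcommand{\wt}{\widetilde}
\newcommand{\ft}{\widehat}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wk}[1]{\mathopen{:}#1\mathclose{:}}
\DeclareMathOperator{\Div}{Div}

\begin{document}

\title[Invariant measures for singular SDNLW]{Invariant measures for the stochastic cubic nonlinear wave equation in the singular regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the renormalised equation $\dt^2u+\dt u+u-\Delta u+\wk{u^3}=\sqrt2\jb{\nabla}^{-s}\xi$ on $\T^d$, $d=2,3$, for $s\le\frac d2-1$. In this regime solutions are not functions, and there is no Gibbs measure unless $s=0$. For $s$ close to $\frac d2-1$, we construct an invariant measure and show that it is unique. It is absolutely continuous with respect to the invariant Gaussian measure of the linear equation when $d=2$, and singular with respect to it when $d=3$.
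\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the renormalised stochastic damped nonlinear wave equation (SDNLW)
\begin{equation}\label{SDNLW}
\dt^2u+\dt u+u-\Delta u+\wk{u^3}=\sqrt2\,\jb{\nabla}^{-s}\xi,\qquad(t,x)\in\R_+\times\T^d,\quad d\in\{2,3\}.
\end{equation}
Here $\xi$ is a space-time white noise, $\jb\nabla=(1-\Delta)^{1/2}$, and $\wk{u^3}$ is the Wick cube. We regard \eqref{SDNLW} as an evolution for $\bu=(u,\dt u)$ in the spaces $\HH^\alpha=H^\alpha\times H^{\alpha-1}$. Without the cubic term, the dynamics preserves the Gaussian measure
\[
d\vec\mu_s=Z^{-1}\exp\Big(-\tfrac12\|u\|_{H^{1+s}}^2-\tfrac12\|v\|_{H^s}^2\Big)\,du\,dv .
\]
Its samples have regularity just below $-\sigma$, where
\[
\sigma:=\tfrac d2-1-s .
\]
We call $\sigma\ge0$ the \emph{singular regime}. There $u$ is only a distribution, and the renormalisation is necessary.

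For $s=0$, \eqref{SDNLW} is the canonical stochastic quantisation equation of the $\Phi^4_d$ measure. Its invariant measure is explicit, and the long-time theory rests on this fact. See \cite{GKOT,Tol} for $d=2$, and \cite{BDNY} for the undamped equation with $d=3$. For $s\ne0$, the $n$-th Fourier mode is coupled to a heat bath at temperature $\jb n^{-2s}$. An invariant measure is then a non-equilibrium steady state, and no formula for it is known.

For $d=2$ and $s>0$, Forlano and Tolomeo proved that the unrenormalised equation has a unique invariant measure \cite{FT1}. In \cite{FT} they interpreted this equation as a hyperbolic $\Phi^4$ model in dimension $2-2s$, and asked whether its invariant measure is absolutely continuous with respect to $\vec\mu_s$. As a step in this direction, they showed that $\vec\mu_s$ is quasi-invariant. The corresponding question for the two-dimensional Navier--Stokes equations was answered by Coe, Hairer and Tolomeo \cite{CHT}. For ergodicity of the cubic wave equation on $\T^3$ with regular noise, see \cite{LL}. In all these works the solutions are functions.

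In the singular regime, local well-posedness is studied in \cite{GKO,LR} for $d=2$ and in \cite{OPT,OWZ} for $d=3$. The energy method of Burq and Tzvetkov \cite{BT} gives global solutions for $\sigma<0$. The $I$-method of \cite{GKOT} reaches the borderline case $d=2$, $\sigma=0$, with bounds that grow doubly exponentially in time. For $d=3$ and $0<s\le\frac12$, global existence is posed as a problem in \cite[Section 1.1]{OWZ}. To our knowledge, no invariant measure has been constructed for \eqref{SDNLW} with $\sigma\ge0$ and $s\ne0$. We construct one for small $\sigma$, and we answer the question of \cite{FT} for it. The answer depends on the dimension.

Let $\Psi$ solve the linear equation with $\bPsi(0)\sim\vec\mu_s$. We call $\bu_0=\bPsi(0)+\bw_0$ an \emph{admissible} initial condition if $\bw_0\in\HH^\gamma$ almost surely and $(\bPsi(0),\bw_0)$ is independent of $\xi|_{t>0}$. The exponent $\gamma<1$ is fixed below. The joint law of $\bPsi(0)$ and $\bw_0$ is arbitrary. The solution is $u=\Psi+w$, where $\bw(0)=\bw_0$ and
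\begin{equation}\label{weq}
\dt^2w+\dt w+(1-\Delta)w+\NN(w)=0,\qquad\NN(w):=w^3+3w^2\Psi+3w\Psi^{(2)}+\Psi^{(3)} .
\end{equation}
Here $\Psi^{(j)}$ denotes the $j$-th Wick power of $\Psi$.

\begin{theorem}\label{THM:erg}
There are absolute constants $\sigma_0>0$ and $\gamma\in(\frac9{10},1)$ such that the following hold for $d\in\{2,3\}$ and $0\le\sigma\le\sigma_0$.
\begin{enumerate}
\item[(i)] Every admissible initial condition generates a global solution. For every $p<\infty$ there is $C_p$, independent of the initial condition, such that for all $R\geq1$,
\[
\limsup_{t\to\infty}\PP\big(\|\bw(t)\|_{\HH^\gamma}>R\big)\le C_pR^{-p}.
\]
\item[(ii)] Exactly one law $\vec\rho_s$ of an admissible initial condition is invariant under \eqref{SDNLW}. For every admissible initial condition, $\frac1T\int_0^T\delta_{\bu(t)}\,dt$ converges almost surely to $\vec\rho_s$ as $T\to\infty$, weakly in the space of probability measures on $\HH^{-1}$.
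\end{enumerate}
\end{theorem}

\begin{theorem}\label{THM:dich}
Let $0\le\sigma\le\sigma_0$.
\begin{enumerate}
\item[(i)] If $d=2$, then $\vec\rho_s$ is absolutely continuous with respect to $\vec\mu_s$.
\item[(ii)] If $d=3$, then $\vec\rho_s$ and $\vec\mu_s$ are mutually singular. This includes the endpoint $s=\frac12$.
\end{enumerate}
\end{theorem}

\subsection{Outline of the proof}
The basis of both theorems is a bound on $w$ that is uniform in time. Suppose that $w$ has energy $E\gg1$. The derivative of the energy contains $\int\dt w\,w^2\Psi$, which is of order $E\|\Psi\|_{L^\infty}$. This overwhelms the damping as soon as $\Psi$ is unbounded. We remove this term by replacing $\Psi$ with a solution of the linear equation with a potential $V\approx3w^2$. Such a step is familiar from the local theory of Bringmann \cite{Bri} and of Deng, Nahmod and Yue \cite{DNY}, where the potential is independent of the modes on which it acts. For large solutions over long times we have no such independence, and two other facts take its place.

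First, the potential energy of a defocusing wave cannot concentrate (Proposition \ref{PROP:nc}). The stress-energy tensor of a wave is not positive in general \cite[Section 4.1]{Se2}. We show that it becomes positive, up to an acceptable error, after averaging at scale $E^{-1/4}$. Serre's compensated integrability \cite{Se} then applies. As a result, $3w^2$ is close to an element of a fixed finite set $\VV_0$ of potentials.

Second, by Gaussian isoperimetry, the linear estimates hold for all $V\in\VV_0$ at once, after a Cameron--Martin shift of size $(\log|\VV_0|)^{1/2}$ (Lemma \ref{LEM:dec}). The energy of this shift is much smaller than $E$, so it can be placed in the remainder. Low frequencies are treated with an artificial damping, as in \cite{Fla}, and very high frequencies with the $I$-method \cite{CKSTT,GKOT}. Uniqueness then follows by asymptotic coupling \cite{HMS,GMR,FT1}.

For Theorem \ref{THM:dich} (i), we show that under $\vec\rho_s$ the modes $L<|n|\le2L$ are Gaussian and independent of the lower ones, up to $L^{-c}$ in total variation. Multilinear smoothing, in the spirit of \cite{OO}, reduces the nonlinearity on these modes to a potential, which essentially rotates them. The comparison with a dynamics that preserves the Gaussian measure, and the delayed use of Girsanov's theorem, are inspired by \cite{CHT,MS}.

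For Theorem \ref{THM:dich} (ii), we exhibit a statistic that separates the two measures, as is done for other equations in \cite{HKN,CT,Coe}. Ours measures the correlation of three almost collinear waves. These waves interact resonantly through the zero mode, and the effect does not cancel because their temperatures differ.

\subsection{Further remarks}

\begin{remark}
The constant $\sigma_0$ is effective but very small. The proof does not cover the whole range of the local theory, which for $d=3$ is $s>0$ \cite{OWZ}. In Theorem \ref{THM:dich} (i), we do not prove that the density is strictly positive.
\end{remark}

\begin{remark}
Hairer, Kusuoka and Nagoji \cite{HKN} proved singularity for a class of parabolic equations. Two reasons are given in \cite{FT} for the absence of this phenomenon when $d=2$ and $s>0$: the nonlinearity is a function, and the Hamiltonian structure produces cancellations. Theorem \ref{THM:dich} shows that the first is not necessary for $d=2$, and that the second is not sufficient for $d=3$.
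\end{remark}

\begin{remark}
Uniqueness is asserted among admissible laws. Some restriction is needed, since the wave flow does not smooth and \eqref{SDNLW} has no meaning for a general distribution. The uniqueness result of \cite{Tol} for $s=0$ is also conditional.
\end{remark}

\section{Preliminaries}

\noindent\textbf{Notations.}
We equip $\T^d=(\R/2\pi\Z)^d$ with normalised Lebesgue measure, and set $e_n=e^{in\cdot x}$, $\La=\jb\nabla$ and $\omega_n=(|n|^2+\frac34)^{1/2}$. The sharp projections onto $\{|n|\le L\}$, $\{|n|>L\}$ and a set $D\subset\Z^d$ are $\Pi_L$, $\Pi_{>L}$ and $\Pi_D$. Smooth Littlewood--Paley projections are denoted by $P_N$ and $P_{\le N}$. We set $\LL=\dt^2+\dt+\La^2$. Its propagator $S(t)$ satisfies $\|S(t)\|_{\HH^\alpha\to\HH^\alpha}\les e^{-t/2}$, and $\DD F$ is the solution of $\LL f=F$ with zero data at time $0$. For a function $f$ of time, $\|f(t)\|_{\HH^\alpha}$ is the norm of the pair $(f(t),\dt f(t))$.

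We fix a small absolute constant $\ka\le\frac1{100}$ and put
\[
\gamma=1-3\ka,\qquad\sigma_0=\ka/4 .
\]
Implicit constants may depend on $\ka$. Each argument below involves one large parameter, $E$, $L$ or $N$. When it is $E$, we write $A\lap B$ if $A\le E^{C\ka}B$ for all large $E$, \emph{with $C$ independent of $\ka$}; similarly for $L$ and $N$. Only finitely many such $C$ occur, and $\ka$ is chosen small in terms of them.

\subsection{Function spaces}
Let $\CC^\alpha=B^\alpha_{\infty,\infty}$. We use the standard product estimates (see \cite{BCD})
\begin{gather}
\|fg\|_{H^{-2\ka}}\les\|f\|_{H^{2\ka}}\|g\|_{\CC^{-\ka}},\label{prod1}\\
\|f_1f_2\|_{H^{1/4}}\les\|f_1\|_{H^\gamma}\|f_2\|_{H^\gamma},\qquad\|f_1f_2f_3\|_{H^{1/4}}\les\prod_j\|f_j\|_{W^{1/4,6}}.\label{prod2}
\end{gather}
If $V=\Pi_KV$, $f=\Pi_{>100K}f$ and $|\alpha|\le1$, then
\begin{equation}\label{comm}
\|[\La^\alpha,V]f\|_{L^2}\les\|\nabla V\|_{L^\infty}\|f\|_{H^{\alpha-1}}.
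\end{equation}
Indeed, $VP_Nf$ has frequency $\sim N$, and the kernel of $\La^\alpha$ smoothly localised to such frequencies has first absolute moment $O(N^{\alpha-1})$.

For an interval $J=[t_0,t_1]$ with $|J|\le1$, set $\|f\|_{X(J)}=\|f\|_{C(J;\HH^\gamma)}+\|f\|_{L^{7/2}(J;W^{1/4,6})}$. Then
\begin{equation}\label{Str}
\|f\|_{X(J)}\les\|f(t_0)\|_{\HH^\gamma}+\|\LL f\|_{L^1(J;H^{\gamma-1})}.
\end{equation}
For $d=2$ this follows from Sobolev embedding. For $d=3$ it is the Strichartz estimate for the admissible pair $(\frac72,6)$, which costs $\frac57\le\gamma-\frac14$ derivatives. It holds on $\T^3$ by finite speed of propagation; see \cite{OPT}.

\subsection{A non-concentration estimate}
Serre's inequality \cite[Theorem 2.3]{Se} states that a smooth, compactly supported field $\mathsf A$ of symmetric positive semi-definite $(d+1)\times(d+1)$ matrices on $\R^{1+d}$ satisfies
\begin{equation}\label{Serre}
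\int(\det\mathsf A)^{1/d}\les\|\Div\mathsf A\|_{L^1}^{1+1/d},
\end{equation}
where the divergence is taken row by row. Let $H(\phi)=\frac12\|\phi\|_{\HH^1}^2+\frac14\int\phi^4$.

\begin{proposition}\label{PROP:nc}
Let $E,T\ge1$ and $0<t_0\le T$. Let $(\phi,\dt\phi)\in C([0,t_0];\HH^1)$ satisfy
\[
\dt^2\phi-\Delta\phi+\phi^3=F,\qquad\sup_tH(\phi)\le E,\qquad\|F\|_{L^1_tL^2_x}\les TE^{1/2}.
\]
Then, for $1\le\theta\le E$,
\[
\int_0^{t_0}\!\!\int\phi^4\,\mathbf 1_{\{|\phi|>\theta E^{1/4}\}}\les T^2E\,\theta^{-1/8}.
\]
\end{proposition}

\begin{proof}
Let $r=E^{-1/4}$. Time intervals of length $O(r)$ contribute $O(E^{3/4})$. We may therefore assume $t_0\ge5r$ and integrate over $[2r,t_0-2r]$ only. Set
\[
\mathsf v=(\dt\phi,-\nabla\phi),\quad\eta=\operatorname{diag}(-1,1,\dots,1),\quad\mathfrak l=\tfrac12(\dt\phi)^2-\tfrac12|\nabla\phi|^2-\tfrac14\phi^4,\quad\mathsf T=\mathsf v\otimes\mathsf v+\mathfrak l\,\eta .
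\]
Since $(\dt^2-\Delta)\phi\in L^1_tL^2_x$, the following identities hold in the sense of distributions:
\begin{equation}\label{ids}
\Div\mathsf T=F\mathsf v,\qquad(\dt\phi)^2-|\nabla\phi|^2=\phi^4+\tfrac12(\dt^2-\Delta)(\phi^2)-F\phi .
\end{equation}
The entry $e=\mathsf T_{00}=\frac12|\mathsf v|^2+\frac14\phi^4$ is the energy density, and $|\mathsf T|\les e$.

\emph{Step 1: positivity of the averaged tensor.}
Fix $\psi\in C_c^\infty(\R^{1+d})$, supported in the unit ball and positive on the closed ball of radius $\frac12$, with $\int\psi^4=1$. A bar denotes space-time convolution with $r^{-d-1}\psi^4(\cdot/r)$. Put
\[
\mathfrak p=\overline{\phi^4},\qquad\mathsf B=\overline{\mathsf v\otimes\mathsf v},\qquad\mathfrak d=\mathsf B_{00}-\sum_{j\ge1}\mathsf B_{jj},\qquad\vartheta=E+\overline{|F\phi|}.
\]
Then $\bar{\mathfrak l}=\frac12\mathfrak d-\frac14\mathfrak p$. Second derivatives of $\psi^4$ are $O(\psi^2)$. Hence \eqref{ids} and the Cauchy--Schwarz inequality give
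\[
|\mathfrak d-\mathfrak p|\le Cr^{-2}\mathfrak p^{1/2}+\overline{|F\phi|}\le\tfrac1{20}\mathfrak p+C_1\vartheta .
\]
We claim that $\mathsf A=\overline{\mathsf T}+26C_1\vartheta\,\mathrm{Id}$ is positive semi-definite, with $\det\mathsf A\gtrsim\mathfrak p^{d+1}$.

If $\mathfrak p<20C_1\vartheta$, then $|\bar{\mathfrak l}|\le6C_1\vartheta$, so $\mathsf A\ge\mathfrak p\,\mathrm{Id}$. Otherwise $|\mathfrak d-\mathfrak p|\le\mathfrak p/10$. In that case $\bar{\mathfrak l}\ge\mathfrak p/5$, $\mathfrak d-\bar{\mathfrak l}\ge\mathfrak p/2$ and $\mathsf B_{00}>0$. Let $\zeta=(\zeta_0,\zeta')$ be the first column of $\mathsf B$ divided by $\mathsf B_{00}^{1/2}$. Since $\mathsf B\ge0$, its Schur complement is nonnegative, that is, $\mathsf B\ge\zeta\otimes\zeta$. In particular $\zeta_0^2-|\zeta'|^2\ge\mathfrak d$, and
\[
\det(\zeta\otimes\zeta+\bar{\mathfrak l}\eta)=\bar{\mathfrak l}^{\,d}\big(\zeta_0^2-|\zeta'|^2-\bar{\mathfrak l}\big)\gtrsim\mathfrak p^{d+1}.
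\]
The lower $d\times d$ block of $\zeta\otimes\zeta+\bar{\mathfrak l}\eta$ is positive definite, hence so is the whole matrix. As $\mathsf A\ge\zeta\otimes\zeta+\bar{\mathfrak l}\eta$, the claim follows.

\emph{Step 2: gain of integrability.}
Extend $\mathsf A$ periodically in $x$ and apply \eqref{Serre} to $\chi_0(t)\chi_1(x)\mathsf A$. Here $\chi_1$ is a fixed cutoff, equal to $1$ on a fundamental domain. The cutoff $\chi_0$ equals $1$ on $[2r,t_0-2r]$, is supported in $(r,t_0-r)$, and satisfies $|\chi_0'|\les r^{-1}$. We have
\[
\|F\mathsf v\|_{L^1}\les TE,\qquad r^{-1}\|F\phi\|_{L^1}\les TE,\qquad\sup_t\int|\mathsf T|\,dx\les E .
\]
The divergence therefore has $L^1$ norm $O(TE)$, and
\begin{equation}\label{gain}
\|\mathfrak p\|_{L^{1+1/d}([2r,t_0-2r]\times\T^d)}\les TE .
\end{equation}

\emph{Step 3: conclusion.}
Partition $[2r,t_0-2r]\times\T^d$ into cells $J\times Q$ with sides between $r/8$ and $r/4$. Testing $\dt e-\operatorname{div}(\dt\phi\nabla\phi)=F\dt\phi$ with a cutoff adapted to $Q$ gives
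\[
\sup_{t\in J}\int_Qe\les\int_J\int_{3Q}\big(r^{-1}e+|F\dt\phi|\big).
\]
The sum of the right-hand side over all cells is $O(r^{-1}TE)$. Call a cell bad if the left-hand side exceeds $\theta^{1/2}Er^d$. The bad cells then have total measure $O(T\theta^{-1/2})$. On each cell, the integral of $\phi^4$ is bounded by a constant times that of $\mathfrak p$. By \eqref{gain} and H\"older's inequality, the bad cells contribute $O(T^2E\theta^{-1/8})$.

On a good cell, the embedding $H^1\subset L^6$, applied to $r\phi(t,r\,\cdot)$, gives $\int_Q\phi^6\les\theta^{3/2}E^{3/2}r^d$. So the good cells contribute $O(TE\theta^{-1/2})$.
\end{proof}

\subsection{The white noise and stochastic convolution}
The process $\Psi$ solves $\LL\Psi=\sqrt2\La^{-s}\xi$. It is stationary, with
\begin{equation}\label{cov}
\E\big[\ft\Psi(t,n)\overline{\ft\Psi(0,n)}\big]=\jb n^{-d+2\sigma}e^{-|t|/2}\Big(\cos(\omega_nt)+\frac{\sin(\omega_n|t|)}{2\omega_n}\Big).
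\end{equation}
Let $c_N=\E(P_{\le N}\Psi)^2$. We define $\Psi^{(2)}$ and $\Psi^{(3)}$ as the limits of $(P_{\le N}\Psi)^2-c_N$ and $(P_{\le N}\Psi)^3-3c_NP_{\le N}\Psi$, and we set $\Psi^{(0)}=1$, $\Psi^{(1)}=\Psi$. Since $3\sigma<\ka$, the standard Wiener chaos estimates (see \cite[Section 2]{GKO} and \cite{OPT}) show that these limits exist in $C([0,1];\CC^{-\ka})$, in every $L^p(\Omega)$ and almost surely along dyadic $N$. Moreover,
\begin{equation}\label{wickvar}
\E|\ft{\Psi^{(j)}}(t,n)|^2\les\jb n^{-d+2\ka},\qquad j\le3 .
\end{equation}
The same bounds hold for the Wick powers of $\Pi_{>\ell}\Psi$, uniformly in $\ell$. We write $Y(J)=1+\sum_{j=1}^3\|\Psi^{(j)}\|_{C(J;\CC^{-\ka})}$.

The Cameron--Martin space of $(\bPsi(0),\xi|_{[0,T]})$ consists of the pairs $(\bk,h)\in\HH^{1+s}\times L^2([0,T]\times\T^d)$. Let $\psi_{\bk,h}$ solve $\LL\psi=\sqrt2\La^{-s}h$ with data $\bk$. Borell's isoperimetric inequality \cite{Bor} gives the following. If $\mathcal G\subset C([0,T];H^{-1})$ is closed and $\PP(\Psi\in\mathcal G)\ge\frac12$, then
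\begin{equation}\label{Borell}
\PP\big(\Psi-\psi_{\bk,h}\in\mathcal G\text{ for some }\|(\bk,h)\|\le\varrho\big)\ge1-e^{-\varrho^2/2}.
\end{equation}

\begin{lemma}\label{LEM:gauss}
Let $T\ge1$, and let $f$ be a process on $[0,T]$ that depends linearly on $(\bPsi(0),\xi)$. Suppose that its value at each $(\bk,h)$ is bounded in $L^\infty_t\HH^{1+s}$ by $\Gamma\|(\bk,h)\|$. Then, for all large $p$,
\[
\E|\ft f(t,n)|^2+\jb n^{-2}\E|\dt\ft f(t,n)|^2\les\Gamma^2\jb n^{-d+2\sigma},\qquad\E\|f\|_{L^\infty_t\CC^{-\ka}}^p\les_pT\,\Gamma^p .
\]
\end{lemma}

\begin{proof}
The standard deviation of a real linear functional equals its supremum over the Cameron--Martin unit ball. This gives the first bound. It also shows that $P_Nf(t,x)$ and $N^{-1}\nabla_{t,x}P_Nf(t,x)$ have standard deviation $O(\Gamma N^\sigma)$. By Sobolev embedding in $(t,x)$ at scale $N^{-1}$, we get $\E\|P_Nf\|_{L^\infty_{t,x}}^p\les T\Gamma^pN^{p\sigma+d+1}$. Now sum over $N$.
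\end{proof}

We use Girsanov's theorem in two forms; see \cite[Chapters 6 and 7]{LS}. Let $\xi$ be a white noise for a filtration $(\FF_t)$, and let $h$ be a progressively measurable $L^2$-valued process supported in $t\ge t_0$.
\begin{enumerate}
\item[(G1)] Suppose $\|h\|_{L^2_{t,x}}<\infty$ almost surely, and let $\mathsf x$ be $\FF_{t_0}$-measurable. Then the law of $(\mathsf x,\xi+h)$ is absolutely continuous with respect to that of $(\mathsf x,\xi)$. Their total variation distance is $O\big((\E\|h\|_{L^2_{t,x}}^2)^{1/2}\big)$.
\item[(G2)] Suppose $\|h\|_{L^2_{t,x}}^2\le A$ almost surely. Then $\xi+h$ is an $(\FF_t)$-white noise under an equivalent measure $\QQ$ that agrees with $\PP$ on $\FF_{t_0}$. Moreover, $\|\PP-\QQ\|_{TV}\les A^{1/2}$ and $\PP(\cdot)\le e^A\,\QQ(\cdot)^{1/2}$.
\end{enumerate}

\section{The flow for \eqref{SDNLW}}

\subsection{Local well-posedness}
By \eqref{prod1} and \eqref{prod2}, for $|J|\le1$,
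\begin{equation}\label{Nest}
\|\NN(w)-\NN(w')\|_{L^1(J;H^{-2\ka})}\les|J|^{1/7}\big(Y(J)+\|w\|_{X(J)}+\|w'\|_{X(J)}\big)^2\|w-w'\|_{X(J)}.
\end{equation}
Together with \eqref{Str}, this gives the following by contraction. If $Y([0,1])+\|\bw_0\|_{\HH^\gamma}\le R$, then \eqref{weq} has a unique solution in $X([0,cR^{-14}])$, of norm $O(R)$. The solution continues for as long as its $\HH^\gamma$ norm stays bounded, and it depends continuously on $\bw_0$ and the $\Psi^{(j)}$.

Hence $u$ is the limit of the solutions of $\LL u_N+u_N^3-3c_Nu_N=\sqrt2\La^{-s}P_{\le N}\xi$ with data $P_{\le N}\bu_0$. In particular, $u$ is an adapted function of $(\bu_0,\xi)$, and it does not depend on how $\bu_0$ is decomposed.

\subsection{Decompositions adapted to a potential}
Let $E$ be large, and set
\[
T=E^\ka,\qquad K=E^{11/40},\qquad M=E^{18/40},\qquad\lambda=E^{2/40}.
\]
Let $\VV$ be the set of real trigonometric polynomials on $(\R/2T\Z)\times\T^d$ with space-time frequencies of modulus at most $K$ and with $\|V\|_{L^\infty}\le K^2$. By Bernstein's inequality, $\|\nabla_{t,x}V\|_{L^\infty}\les K^3$ on $\VV$. This set is a ball in a space of dimension $O(TK^{d+1})$. It therefore contains a $1$-net $\VV_0$ for the $L^\infty$ norm with
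\[
\log|\VV_0|\lap K^{d+1}.
\]

\begin{lemma}\label{LEM:dec}
There is an event $\Omega_E$, with $\PP(\Omega_E^c)\les_pE^{-p}$ for all $p$, on which $Y([0,T])\le E^\ka$ and the following holds. For every $V\in\VV_0$ there is a decomposition $\Psi=z+Z+y$ on $[0,T]$ with $\LL y=Vz+g$ and
\[
\|z\|_{L^\infty_t\CC^{-\ka}}\lap1,\qquad\|Z\|_{L^\infty_t\CC^{-\ka}}\lap E^{-1/40},\qquad\|y(0)\|_{\HH^\gamma}+\|g\|_{L^1_tH^{\gamma-1}}\lap E^{19/40}.
\]
\end{lemma}

\begin{proof}
\emph{Low frequencies.}
Let $Z$ solve $\dt^2Z+\lambda\dt Z+\La^2Z=\sqrt2\La^{-s}\Pi_M\xi$ with zero data. With $h$ in place of $\xi$, the energy identity gives $\frac d{dt}\|Z\|_{\HH^{1+s}}^2\le\lambda^{-1}\|h(t)\|_{L^2}^2$. So Lemma \ref{LEM:gauss} applies with $\Gamma=\lambda^{-1/2}$. By Chebyshev's inequality, outside an event of probability $O_p(E^{-p})$ we have the stated bounds on $Y$ and $Z$, and also
\[
\lambda\|\dt Z\|_{L^2_{t,x}}+\|\Pi_M\Psi(0)\|_{\HH^1}\lap\lambda^{1/2}M=E^{19/40}.
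\]

\emph{High frequencies.}
Fix $V\in\VV_0$. Suppose that $f=\Pi_{>M}f$ solves $\LL f+\Pi_{>M}(Vf)=F$, and put
\[
\mathsf e=\|f\|_{\HH^{1+s}}^2+\int V(\La^sf)^2 .
\]
Since $K\ll M$, we have $\mathsf e\sim\|f\|_{\HH^{1+s}}^2$. By \eqref{comm} and the bound on $\dt V$,
\[
\mathsf e'\les K^3M^{-2}\mathsf e+\mathsf e^{1/2}\|F\|_{H^s}.
\]
As $TK^3M^{-2}\le1$, it follows that
\begin{equation}\label{linV}
\|f\|_{L^\infty_t\HH^{1+s}}\les\|f(0)\|_{\HH^{1+s}}+\|F\|_{L^1_tH^s}.
\end{equation}

For $\psi\in C([0,T];H^{-1})$, let $z^V[\psi]$ be the solution of $z=\Pi_{>M}\psi-\DD\Pi_{>M}(Vz)$. This defines a bounded linear map on $C([0,T];H^{-1})$. The function $z^V[\psi_{\bk,h}]$ solves the equation above with data $\Pi_{>M}\bk$ and $F=\sqrt2\Pi_{>M}\La^{-s}h$. By \eqref{linV}, Lemma \ref{LEM:gauss} applies to $z^V[\Psi]$ with $\Gamma\les T^{1/2}$. Hence, for a suitable absolute constant $C$, the closed set
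\[
\mathcal G_V=\Big\{\psi:\ \|z^V[\psi]\|_{L^\infty_t\CC^{-\ka}}\le E^{C\ka},\ \ \|\Pi_{M+K}z^V[\psi]\|_{L^2_{t,x}}\le E^{C\ka}(K/M)^{1/2}\Big\}
\]
satisfies $\PP(\Psi\in\mathcal G_V)\ge\frac12$. Apply \eqref{Borell} with $\varrho^2=2\log|\VV_0|+2E^\ka$, and take a union bound. Outside an event of probability $e^{-E^\ka}$, for every $V\in\VV_0$ there is $(\bk,h)$ with
\[
\Psi-\psi_{\bk,h}\in\mathcal G_V,\qquad\|(\bk,h)\|\lap K^{(d+1)/2}.
\]

Set $z=z^V[\Psi-\psi_{\bk,h}]$ and $y=\Psi-z-Z$. Then
\[
y=\DD\Pi_{>M}(Vz)+\Pi_{>M}\psi_{\bk,h}+\Pi_M\Psi-Z .
\]
So $y$ has data $\Pi_{>M}\bk+\Pi_M\bPsi(0)$, and $\LL y=Vz+g$ with
\[
g=-\Pi_M(V\,\Pi_{M+K}z)+\sqrt2\,\Pi_{>M}\La^{-s}h+(\lambda-1)\dt Z .
\]
The first term of $g$ is $\lap K^2(K/M)^{1/2}\le E^{19/40}$ in $L^2_{t,x}$. Since $\gamma-1-s\le1-\frac d2$, the terms containing $\bk$ and $h$ are $\lap M^{1-d/2}K^{(d+1)/2}$ in the required norms. This equals $E^{33/80}$ for $d=2$ and $E^{13/40}$ for $d=3$.
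\end{proof}

\subsection{Long-time bounds}
Let $\EE(\bw)=\|\bw\|_{\HH^\gamma}^2+\|w\|_{L^4}^4$ and $\beta=\frac1{2000}$.

\begin{proposition}\label{PROP:main}
Let $E$ be large. On $\Omega_E$, every $\bw_0$ with $\EE(\bw_0)\le E^{1-\beta}$ generates a solution of \eqref{weq} on $[0,T]$, and
\[
\EE(\bw(t))\le E^{\beta/2}\Theta(t),\qquad\text{where }\Theta(t):=e^{-t/2}\EE(\bw_0)+E^{1-2\beta}.
\]
\end{proposition}

\begin{proof}
The function $D(t)=\min_{V\in\VV_0}\|3w^2-V\|_{L^2([0,t]\times\T^d)}$ is continuous, and $D(0)=0$. Suppose that the solution exists on $[0,t_0]\subset[0,T]$, with
\begin{equation}\label{boot}
\sup_{t\le t_0}\EE(\bw(t))\le E,\qquad D(t_0)\le E^{1/2-\beta}.
\end{equation}
We will show that
\begin{equation}\label{boot2}
\EE(\bw(t))\lap\Theta(t)\quad\text{for }t\le t_0,\qquad D(t_0)\lap E^{1/2-1/1280}.
\end{equation}
For small $\ka$ this strictly improves \eqref{boot}, and the proposition follows by continuity. Let $V$ attain the minimum in $D(t_0)$. Take $z,Z,y,g$ from Lemma \ref{LEM:dec} and set $\wt w=w+y$. All norms in time are taken over $[0,t_0]$.

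\emph{Step 1: rough bounds.}
By \eqref{prod1}, $\|Vz\|_{H^{-2\ka}}\lap K^2$. By \eqref{Str}, $\|y\|_{X(J)}\le E^{3/5}$ whenever $|J|\le1$. The local theory applies to $w$ on intervals of length $cE^{-7}$. Hence
\begin{equation}\label{rough}
\|\wt w\|_{L^\infty_t\HH^\gamma}\le E,\qquad\|\wt w\|_{L^3_tW^{1/4,6}}^3\le E^9 .
\end{equation}
We also have $\|y\|_{\CC^{-\ka}}=\|\Psi-z-Z\|_{\CC^{-\ka}}\lap1$. Interpolating with the $H^\gamma$ bound, with $p=\frac2{5\ka}$, gives $\|P_Ny\|_{L^p}\lap N^{\ka-5\ka\gamma}\le N^{-3\ka}$. Likewise $\|P_N\wt w\|_{L^3}\les\|P_N\wt w\|_{L^4}^{1-3\ka}\|P_N\wt w\|_{L^2}^{3\ka}$. Thus, at each time,
\begin{equation}\label{ybd}
\|y\|_{W^{2\ka,8}}\lap1,\qquad\|\wt w\|_{L^4}+\|\wt w\|_{W^{2\ka,3}}\lap E^{1/4}.
\end{equation}

\emph{Step 2: the equation for $\wt w$.}
Substituting $w=\wt w-y$ in \eqref{weq} gives
\begin{gather*}
\LL\wt w+\wt w^3=-(3\wt w^2-V)z-3\wt w^2Z-\mathcal R+g,\\
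\mathcal R=3\wt wy^2-y^3+(3y^2-6\wt wy)\Psi+3w\Psi^{(2)}+\Psi^{(3)}.
\end{gather*}
By \eqref{prod1}, \eqref{ybd} and the fractional Leibniz rule, $\|\mathcal R\|_{H^{-2\ka}}\lap E^{1/4}$. By \eqref{prod2} and \eqref{rough}, both $f=\wt w^2$ and $f=3\wt w^2-V$ satisfy $\|f\|_{H^{1/4}}\les E^2$. Interpolation then gives $\|f\|_{H^{2\ka}}\lap1+\|f\|_{L^2}$. Moreover, $\|\wt w^2-w^2\|_{L^2}\lap E^{1/4}$. By \eqref{prod1}, \eqref{boot} and Lemma \ref{LEM:dec}, we obtain
\begin{equation}\label{rhs}
\|\LL\wt w+\wt w^3\|_{L^1_tH^{\gamma-1}}\lap E^{1/2-\beta}.
\end{equation}

Let $I$ be the multiplier with symbol $m(n/E^{40})$. Here $m$ is smooth, positive and radial, equals $1$ on the unit ball, and equals $|\cdot|^{-3\ka}$ outside the ball of radius $2$. Then $I$ is bounded on $L^p$ for $1<p<\infty$, and
\[
\|f\|_{H^{\alpha-3\ka}}\les\|If\|_{H^\alpha}\lap\|f\|_{H^{\alpha-3\ka}},\qquad\|(1-I)f\|_{L^p}\les E^{-40\alpha}\|f\|_{W^{\alpha,p}}\quad(\alpha\geq0).
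\]
Put $\phi=I\wt w$. By \eqref{prod2} and \eqref{rough}, $\|\phi^3-I(\wt w^3)\|_{L^1_tL^2_x}\les1$. Since $H^{3/4}\subset L^4$, we also have $\|\phi-\wt w\|_{L^4}\les1$. Therefore
\[
\LL\phi+\phi^3=\mathsf f,\qquad\|\mathsf f\|_{L^1_tL^2_x}\lap E^{1/2-\beta},\qquad\|\phi-w\|_{L^\infty_tL^4_x}\lap1 .
\]

\emph{Step 3: energy decay.}
The functional $H_*=H(\phi)+\int(\frac12\phi\,\dt\phi+\frac14\phi^2)$ lies between $\frac12H(\phi)$ and $2H(\phi)$. It satisfies
\[
H_*'\le-H(\phi)+\int\mathsf f\,(\dt\phi+\tfrac12\phi).
\]
Since $H(\phi(0))\lap\EE(\bw_0)+E^{19/20}$, we get
\begin{equation}\label{Hphi}
H(\phi(t))\lap\Theta(t).
\end{equation}
In particular, $\|\wt w(t)\|_{\HH^\gamma}^2+\|w(t)\|_{L^4}^4\lap\Theta(t)$. To return to $w$, we use
\[
\|Vz\|_{H^{-2\ka}}\lap\|V\|_{L^2}\le3\|w\|_{L^4}^2+\|3w^2-V\|_{L^2}
\]
in Duhamel's formula for $y$. With \eqref{boot}, this gives $\|y(t)\|_{\HH^\gamma}^2\lap\Theta(t)$. The first half of \eqref{boot2} follows.

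\emph{Step 4: a better potential.}
By \eqref{Hphi}, $H(\phi)\le E$. We apply Proposition \ref{PROP:nc} with $F=\mathsf f-\dt\phi-\phi$ and $\theta=E^{1/80}$. It shows that $G=3\min(\phi^2,\theta^2E^{1/2})$ satisfies
\[
\|3\phi^2-G\|_{L^2_{t,x}}\lap E^{1/2-1/1280}.
\]
Extend $G$ by $G(t_0)$ on $[t_0,T]$, and then to an even, $2T$-periodic function of time. The extension satisfies $\|\nabla_{t,x}G\|_{L^2}\lap\theta E^{3/4}$. Convolve it at scale $K^{-1}$ with a nonnegative Schwartz function of integral $1$ whose Fourier transform is supported in the unit ball. Since $K=\theta^2E^{1/4}$, the result $V'$ belongs to $\VV$, and $\|G-V'\|_{L^2}\lap E^{1/2}\theta^{-1}$. Replacing $V'$ by a nearest point of $\VV_0$, and $\phi$ by $w$, proves the second half of \eqref{boot2}.
\end{proof}

\begin{corollary}\label{COR:unif}
Almost surely, \eqref{weq} is globally well-posed for all $\bw_0\in\HH^\gamma$, and Theorem \ref{THM:erg} \textup{(i)} holds. If $\bw_0=0$, or if $(\bPsi,\bw)$ is stationary, then
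\begin{equation}\label{mom}
\sup_{t\geq0}\E\|w\|_{X([t,t+1])}^p\le C_p\qquad\text{for all }p<\infty,
\end{equation}
where $C_p$ does not depend on the solution.
\end{corollary}

\begin{proof}
Define $E$ by $E^{1-\beta}=2^j$. The Borel--Cantelli lemma and Proposition \ref{PROP:main} give global existence. For large $j$, on $\Omega_E$, the bound $\EE(\bw_0)\le2^j$ implies
\[
\sup_{t\le2j+2}\EE(\bw(t))\le4^j,\qquad\EE(\bw(j))\le2^{j-1}.
\]
Let $\varepsilon_j=\PP(\Omega_E^c)$ and $p_j(t)=\PP(\EE(\bw(t))>2^j)$. The event $\Omega_E$ does not depend on $\bw_0$, and $\Psi$ is stationary. Hence
\[
p_j(t)\le
\begin{cases}
\varepsilon_{j+1}+p_{j+1}(t-j-1)&\text{if }t\ge j+1,\\
\varepsilon_{\lfloor j/2\rfloor}+p_{\lfloor j/2\rfloor}(0)&\text{if }t<j+1 .
\end{cases}
\]
Iterating, we obtain $p_j(t)\le C_p2^{-pj}+p_{\lfloor j^*/2\rfloor}(0)$, where $j^*\ge j$ and $j^*\to\infty$ as $t\to\infty$. This proves Theorem \ref{THM:erg} (i). In the two cases of \eqref{mom}, it also gives $p_j(t)\le C_p2^{-pj}$ for all $t$. Then \eqref{mom} follows from the bound on the supremum above and the local theory.
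\end{proof}

\section{The invariant measure}

\subsection{A stationary solution}
Let $\mathfrak M$ be the set of probability measures on $\HH^{-1}\times\HH^\gamma$ with first marginal $\vec\mu_s$. The pair $(\bPsi,\bw)$ is a Markov process, and its semigroup $\mathcal P_t$ acts on $\mathfrak M$.

\begin{lemma}\label{LEM:exist}
There is an ergodic invariant measure in $\mathfrak M$.
\end{lemma}

\begin{proof}
Let $f$ be bounded and continuous. Then $\mathcal P_tf$ is measurable, and it is continuous in the second variable for $\vec\mu_s$-almost every value of the first. By the Scorza--Dragoni theorem, it is continuous on $\mathcal K\times\HH^\gamma$ for compact sets $\mathcal K$ of $\vec\mu_s$-measure arbitrarily close to $1$. Since the first marginal is fixed, $\mathcal P_t$ acts continuously on $\mathfrak M$ for weak convergence.

By \eqref{Nest}, \eqref{mom} and Duhamel's formula,
\[
\E\|\bw(t)-S(t)\bw_0\|_{\HH^{1-2\ka}}\le C
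\]
if $\bw_0=0$ or if the solution is stationary. The embedding $\HH^{1-2\ka}\subset\HH^\gamma$ is compact. The Krylov--Bogoliubov argument therefore gives an invariant element of $\mathfrak M$, and the invariant elements form a compact convex set.

An extreme point of this set is ergodic. Otherwise it would be a nontrivial convex combination of two distinct invariant measures that are absolutely continuous with respect to it. Their first marginals are invariant for the linear equation, hence equal to $\vec\mu_s$. This contradicts extremality.
\end{proof}

Let $(\Psi,w^*)$ be the corresponding stationary solution. We set $u^*=\Psi+w^*$, and define $\vec\rho_s$ as the law of $\bu^*(0)$.

\subsection{Proof of Theorem \ref{THM:erg}}
It remains to prove (ii). Let $u=\Psi+w$ have an admissible initial condition. Gluing the two initial laws along $\bPsi(0)$, we may assume that $u$ and $u^*$ are built from the same $\Psi$. Let $\mathcal A$ be the set of paths whose empirical measures converge to $\vec\rho_s$. By Birkhoff's theorem, $\bu^*\in\mathcal A$ almost surely.

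Fix $\varepsilon>0$. Given $t_0$, let $J_m=[t_0+m,t_0+m+1]$. By Corollary \ref{COR:unif} there is $R$ such that, for all large $t_0$, the event
\[
\mathcal B=\Big\{\|\bw(t_0)-\bw^*(t_0)\|_{\HH^\gamma}\le R,\quad Y(J_m)+\|w^*\|_{X(J_m)}\le R(1+m)\text{ for all }m\ge0\Big\}
\]
has probability at least $1-\varepsilon$. Let $n_m=n_0(1+m)^{2/\ka}$. Let $r$ be the maximal solution, with data $\bw(t_0)-\bw^*(t_0)$ at time $t_0$, of
\[
\LL r=-\Pi_{>n_m}\big(\NN(w^*+r)-\NN(w^*)\big)\quad\text{on }J_m .
\]
On $\mathcal B$, by \eqref{Nest}, the right-hand side is bounded in $L^1(J_m;H^{\gamma-1})$ by
\[
Cn_0^{-\ka}\big(R+\|r\|_{X(J_m)}\big)^2\|r\|_{X(J_m)}.
\]
Take $n_0=n_0(R)$ large. Then \eqref{Str}, the decay of $S(t)$ and a continuity argument show that, on $\mathcal B$, the solution $r$ is global and $\|r\|_{X(J_m)}\les Re^{-m/4}$. Define
\[
h=2^{-1/2}\La^s\Pi_{n_m}\big(\NN(w^*+r)-\NN(w^*)\big)\quad\text{on }J_m .
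\]
The difference of the nonlinearities is $O\big(R^3(1+m)^2e^{-m/4}\big)$ in $L^\infty(J_m;H^{-2})$, and $n_m$ grows polynomially. Hence $\|h\|_{L^2_{t,x}}^2<A$ on $\mathcal B$, for some $A=A(R)$. Let $\bar h$ be $h$, set to zero once $\int_{t_0}^t\|h\|_{L^2}^2$ reaches $A$ or $r$ ceases to exist.

Let $\hat u$ solve \eqref{SDNLW} for $t\ge t_0$, with data $\bu(t_0)$ and noise $\xi+\bar h$. The shift changes $\Psi$ by a function that is smooth in $x$, so the Wick powers change by the binomial formula. By uniqueness, $\hat u=u^*+r$ on $\mathcal B$. Thus $\hat\bu\in\mathcal A$ almost surely on $\mathcal B$. For every $G\in\FF_{t_0}$, (G2) gives
\[
\PP(G\cap\mathcal B)\le e^A\,\QQ\big(G\cap\{\hat\bu\in\mathcal A\}\big)^{1/2}=e^A\,\PP\big(G\cap\{\bu\in\mathcal A\}\big)^{1/2}.
\]
Choose $G=G_{t_0}$ such that $\PP(G\triangle\{\bu\notin\mathcal A\})\to0$ as $t_0\to\infty$. In the limit we get $\PP(\bu\notin\mathcal A)\le\varepsilon$. So $\bu\in\mathcal A$ almost surely. If the law of $\bu_0$ is invariant, taking expectations shows that it equals $\vec\rho_s$. \qed

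\section{Comparison with the Gaussian measure}

In this section $u=\Psi+w$ is the stationary solution, extended to all $t\in\R$. For a random variable $A$, the notation $A\lap B$ now means that $\|A\|_{L^p(\Omega)}\lap B$ for every $p<\infty$. Bounds at a fixed time are uniform in that time. We use \eqref{mom} and Gaussian hypercontractivity without further comment.

\subsection{Two dimensions}
Let $d=2$, so that $s=-\sigma\le0$. For a large dyadic number $L$, set
\[
\ell=L^{1/20},\qquad\delta=\ell^{-1/8},\qquad T=4\log L,\qquad\Pi^+=\Pi_{2L}-\Pi_L .
\]
Write $\Psi_1=\Pi_\ell\Psi$, $\Psi_2=\Psi-\Psi_1$ and $c_\ell'=\E\Psi_1^2$.

\begin{lemma}\label{LEM:smooth}
Let $\Xi$ be one of $\wk{\Psi_2^2}$, $\Psi_1\wk{\Psi_2^2}$ and $\wk{\Psi_2^3}$. For $|k|\le\ell$ and $0\le t\le T$,
\[
\|\DD\Pi_{2L}(e_k\Xi)(t)\|_{\HH^1}\lap\ell^{-1/4}.
\]
\end{lemma}

\begin{proof}
We treat the cubic cases; in the quadratic case one factor is omitted. Splitting $[0,t]$ into intervals $J$ of length at most $1$, it suffices to show that
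\[
\sum_{|n|\le2L}\E\Big|\int_Je^{(\pm i\omega_n-\frac12)(t-t')}\,\ft\Xi(t',n-k)\,dt'\Big|^2\lap\ell^{-1/2}.
\]
Let $C(t,n)$ be the covariance \eqref{cov}. By Wick's theorem, the left-hand side is bounded by a constant times the sum of
\[
\int_J\int_Je^{\pm i\omega_n(t''-t')}e^{-(2t-t'-t'')/2}\prod_{j=1}^3C(t'-t'',n_j)\,dt'dt''
\]
over $|n|\le2L$ and $n_1+n_2+n_3=n-k$, with $|n_1|\ge|n_2|\ge|n_3|$ and $|n_2|>\ell$. Each term is a second moment, hence nonnegative. We may therefore replace the constraints on the $n_j$ by smooth nonnegative cutoffs to $\jb{n_j}\sim N_j$, where $N_1\ge N_2\ge N_3$ are dyadic and $N_2\gtrsim\ell$. We may also restrict to $|n|\les\min(L,N_1)$.

Let $C_N(t,x)$ be the function whose Fourier coefficients are $C(t,n)$ times such a cutoff. For $|t|\le1$,
\[
\|C_N(t)\|_{L^2}\les N^{-1+2\sigma},\qquad\|C_N(t)\|_{L^\infty}\les N^{2\sigma}(1+N|t|)^{-1/2}.
\]
The second bound is the dispersive estimate, which follows from Poisson summation and stationary phase. By the Cauchy--Schwarz inequality in $n$, each dyadic block is bounded by
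\[
\min(L,N_1)\int_{-1}^1\|C_{N_1}C_{N_2}C_{N_3}(t)\|_{L^2}\,dt\les\min(L,N_1)\,N_1^{-1+2\sigma}N_2^{-1/2+2\sigma}N_3^{2\sigma}.
\]
The sum over $N_1,N_2,N_3$ is $\lap\ell^{-1/2}$.
\end{proof}

For a distribution $f$, define
\[
V(f)=3\big((\Pi_\ell f)^2-c'_\ell\big),\qquad\mathcal M(f)=\Pi_L\big[(\Pi_\ell f)^3-3c'_\ell\Pi_\ell f+V(f)\,\Pi_{>\ell}f\big].
\]
Let $U=\Pi_Lu$ and $U^+=\Pi^+u$. By Bernstein's inequality,
\begin{equation}\label{Ubd}
\|U\|_{L^\infty}+\|U^+\|_{L^\infty}+\|\Pi_\ell u\|_{L^\infty}+\ell^{-1}\|\nabla_{t,x}\Pi_\ell u\|_{L^\infty}\lap1 .
\end{equation}

\begin{lemma}\label{LEM:red}
We have
\begin{align*}
\LL U+\mathcal M(U)&=\sqrt2\La^{-s}\Pi_L\xi+F,\\
\LL U^++\Pi^+(V(U)U^+)&=\sqrt2\La^{-s}\Pi^+\xi+F^+,
\end{align*}
where $\|\DD F(t)\|_{\HH^1}+\|\DD F^+(t)\|_{\HH^1}\lap\delta$ for $0\le t\le T$.
\end{lemma}

\begin{proof}
Let $u_1=\Pi_\ell u$ and $w_1=\Pi_\ell w$. Expanding the Wick cube of $u_1+\Psi_2$, we find
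\begin{align*}
\NN(w)&=u_1^3-3c'_\ell u_1+V(U)\Pi_{>\ell}u+\mathcal R,\\
\mathcal R&=\big[\NN(w)-\NN(w_1)\big]-V(U)(w-w_1)+3\Psi_1\wk{\Psi_2^2}+\wk{\Psi_2^3}+3w_1\wk{\Psi_2^2}.
\end{align*}
In two dimensions, $H^{3/4}\subset L^6$ and $H^{3/4}\cdot H^{3/4}\subset H^{1/2}$. Also $\|w-w_1\|_{H^{3/4}}\lap\ell^{-1/4}$. So, after applying $\Pi_{2L}$, the first two terms of $\mathcal R$ are $\lap\ell^{-1/4}$ in $L^2$. The next two terms are covered by Lemma \ref{LEM:smooth}.

In the last term, the frequencies of $w_1$ above $\ell^{1/8}$ contribute $\lap\ell^{-1/8}$ in $L^2$, by \eqref{prod1}. Expand the remaining part of $w_1$ in Fourier series. For a scalar function $a(t)$, and with $\mathbf D$ the pair associated with $\DD f$, we have
\[
\int_0^tS(t-t')\big(0,a(t')f(t')\big)\,dt'=a(t)\mathbf D(t)-\int_0^ta'(t')S(t-t')\mathbf D(t')\,dt'.
\]
Since $\sum_{|k|\le\ell^{1/8}}\big(|\ft w(k)|+|\dt\ft w(k)|\big)\lap\ell^{1/8}$, Lemma \ref{LEM:smooth} bounds this contribution by $\ell^{1/8}\ell^{-1/4}=\delta$.

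Finally, $V(U)$ has frequency at most $2\ell$. The remaining parts of $F$ and $F^+$ therefore involve only the modes of $u$ within distance $2\ell$ of the circles $|n|=L$ and $|n|=2L$. They are $\lap(\ell/L)^{1/2}$ in $L^2$.
\end{proof}

Let $\rho_L$ and $\mu_L$ be the images of $\vec\rho_s$ and $\vec\mu_s$ under $\Pi_L$. Let $\mu^+$ be the image of $\vec\mu_s$ under $\Pi^+$.

\begin{proposition}\label{PROP:TV}
We have $\|\rho_{2L}-\rho_L\otimes\mu^+\|_{TV}\lap\delta^{1/8}$.
\end{proposition}

\begin{proof}
\emph{Step 1: the low modes are almost autonomous.}
The function $U^\sharp=U-\DD F$ solves
\[
\LL U^\sharp+\mathcal M(U^\sharp)=\sqrt2\La^{-s}(\Pi_L\xi+h),\qquad h=2^{-1/2}\La^s\big(\mathcal M(U^\sharp)-\mathcal M(U)\big).
\]
By Lemma \ref{LEM:red}, \eqref{Ubd} and Bernstein's inequality,
\begin{equation}\label{Vsharp}
\|h\|_{L^2}+\|V(U^\sharp)-V(U)\|_{L^\infty}\lap\delta,\qquad\|V(U^\sharp)\|_{L^\infty}+\ell^{-1}\|\nabla_{t,x}V(U^\sharp)\|_{L^\infty}\lap1 .
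\end{equation}
Let $\bar h$ be $h$, set to zero at time $T$ or once $\int_0^t\|h\|_{L^2}^2$ reaches $\delta$. Let $\wt U$ solve the finite-dimensional equation above with $\bar h$ in place of $h$, and with data $\Pi_L\bu(0)$. If it explodes by time $T$, we redefine $\wt U$ to be identically zero. Outside an event of probability $O(\delta)$, we have $\bar h=h$ and $\wt U=U^\sharp$ on $[0,T]$.

Let $\QQ$ be given by (G2), so that $\|\PP-\QQ\|_{TV}\les\delta^{1/2}$. The process $\wt U$ is a function of $\bu(0)$ and $\Pi_L\xi+\bar h$. Under $\QQ$ it is therefore independent of $\Pi^+\xi$ on $[0,T]$.

\emph{Step 2: the shell is almost Gaussian.}
On the range of $\Pi^+$, with the $L^2$ inner product, consider the symmetric operator
\[
B(t)=\La+\tfrac12\La^{-1/2}\Pi^+V(\wt U(t))\La^{-1/2}.
\]
Let $(q,p)$ solve
\begin{equation}\label{qp}
\dt q=Bp,\qquad\dt p=-Bq-p+\sqrt2\,\Pi^+\xi,
\end{equation}
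with standard Gaussian data independent of everything else. For every deterministic symmetric $B(t)$, the identity matrix solves the covariance equation of \eqref{qp}. Hence, under $\QQ$, the vector $(q,p)(T)$ is standard Gaussian and independent of $\wt U$. Define $\mathbf X$ to have low part $(\wt U,\dt\wt U)(T)$ and shell part $(\La^{-1-s}q,\La^{-s}p)(T)$. Under $\QQ$, its law has the form $\nu\otimes\mu^+$.

We compare $\mathbf X$ with $\Pi_{2L}\bu(T)$ on the event $\{\wt U=U^\sharp\}$. Let $f=\La^s(U^+-\DD F^+)$, so that $\|f\|_{L^2}\lap1$. By Lemma \ref{LEM:red}, the pair $(q^*,p^*)=(Bf,\dt f)$ solves \eqref{qp} with the additional forcing
\[
\mathsf f=\Big((\dt B)f,\ \ (B^2-\La^2)f-\La^s\Pi^+(V(U)U^+)\Big).
\]
By \eqref{comm} and \eqref{Vsharp}, conjugating $\Pi^+V(U^\sharp)\Pi^+$ by $\La^{\pm1/2}$ or $\La^s$ changes it by an operator of norm $\lap\ell/L$. Likewise $\|\dt B\|\lap\ell/L$ and $\|B-\La\|\lap L^{-1}$. It follows that $\|\mathsf f\|_{L^2}\lap\delta$.

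The difference $\mathsf d=(q^*-q,p^*-p)$ satisfies $\|\mathsf d(0)\|_{L^2}\lap L$. Treating $B-\La$ as a perturbation of the constant-coefficient system, Gronwall's inequality gives
\[
\|\mathsf d(T)\|_{L^2}\les\exp\Big(\frac CL\int_0^T\|V(U^\sharp)\|_{L^\infty}\,dt\Big)\Big(e^{-T/2}\|\mathsf d(0)\|_{L^2}+\int_0^T\|\mathsf f\|_{L^2}\,dt\Big).
\]
Here $e^{-T/2}=L^{-2}$. Moreover, $\|q^*-\La f\|_{L^2}\lap L^{-1}$, and $\DD F$, $\DD F^+$ are $\lap\delta$ in $\HH^{1+s}$. By Chebyshev's inequality,
\begin{equation}\label{Wass}
\PP\big(\|\Pi_{2L}\bu(T)-\mathbf X\|_{\HH^{1+s}}>\delta^{1/2}\big)\les\delta .
\end{equation}

\emph{Step 3: from distance to total variation.}
Let $Q_\tau$, $\tau\le1$, be the transition kernel of the linear equation on the modes $|n|\le2L$. Since $\|\Pi_{2L}\NN(w)\|_{H^s}\lap1$, stationarity and (G1) give
\[
\|\rho_{2L}-\rho_{2L}Q_\tau\|_{TV}\lap\tau^{1/2}.
\]
Let $\psi$ solve $\LL\psi=0$ with data $\mathbf x-\mathbf x'$. Let $\chi$ be smooth, equal to $1$ near $0$ and to $0$ near $1$. Then $\LL(\chi(t/\tau)\psi)$ is $O(\tau^{-3/2}\|\mathbf x-\mathbf x'\|_{\HH^{1+s}})$ in $L^2([0,\tau];H^s)$. By (G1),
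\begin{equation}\label{Qreg}
\|Q_\tau(\mathbf x,\cdot)-Q_\tau(\mathbf x',\cdot)\|_{TV}\les\tau^{-3/2}\|\mathbf x-\mathbf x'\|_{\HH^{1+s}}.
\end{equation}
Finally, $(\nu\otimes\mu^+)Q_\tau=\nu'\otimes\mu^+$ for some $\nu'$. Combining these facts with \eqref{Wass}, we obtain
\[
\|\rho_{2L}-\nu'\otimes\mu^+\|_{TV}\lap\tau^{1/2}+\tau^{-3/2}\delta^{1/2}+\delta^{1/2}.
\]
Take $\tau=\delta^{1/4}$. Passing to the marginals on $|n|\le L$ shows that $\nu'$ may be replaced by $\rho_L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:dich} \textup{(i)}]
By (G1) and stationarity, $\rho_{2L}\ll\rho_{2L}Q_1$. The Gaussian measures $Q_1(\mathbf x,\cdot)$ are nondegenerate, by \eqref{Qreg}. So each $\rho_L$ has a density $f_L$ with respect to $\mu_L$. By Proposition \ref{PROP:TV}, $\|f_{2L}-f_L\|_{L^1(\vec\mu_s)}\les L^{-c}$ for some $c>0$. Hence $f_L$ converges in $L^1(\vec\mu_s)$ along dyadic $L$, to some $f$. The measures $f\vec\mu_s$ and $\vec\rho_s$ have the same finite-dimensional marginals, so they coincide.
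\end{proof}

\subsection{Three dimensions}
Let $d=3$, so that $s=\frac12-\sigma$. For a pair $(f,\dt f)$, define the amplitudes
\[
a_n=\jb n^s\Big(\dt\ft f(n)+\big(\tfrac12+i\omega_n\big)\ft f(n)\Big).
\]
They satisfy $\dt a_n=(i\omega_n-\frac12)a_n+\jb n^s\ft{\LL f}(n)$. Let $g_n$ and $b_n$ be the amplitudes of $\bPsi(0)$ and $\bw(0)$. For $n$ in an open half-space, the $g_n$ are independent circular complex Gaussians of variance $2$. For $t\ge0$,
\begin{equation}\label{cn}
\E\big[g_n\ft\Psi(-t,-n)\big]=\mathsf c_ne^{(i\omega_n-\frac12)t},\qquad\mathsf c_n=\frac{\frac12+i\omega_n}{\jb n^{2+s}}=\frac{i+O(\jb n^{-1})}{\jb n^{1+s}}.
\end{equation}
Writing $\NN(t)$ for $\NN(w)$ at time $t$, stationarity and Duhamel's formula give
\begin{equation}\label{bn}
b_n=-\jb n^s\int_0^\infty e^{(i\omega_n-\frac12)t}\,\ft\NN(-t,n)\,dt .
\end{equation}

Let $N$ be a large power of $4$. For $m=(m_2,m_3)\in\{0,\dots,N^{1/2}-1\}^2$, define the tube
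\[
D_m=\big\{n\in\Z^3:\ N\le n^{(1)}<5N,\ \ m_i\le N^{1/2}n^{(i)}/n^{(1)}<m_i+1\text{ for }i=2,3\big\}.
\]
These $N$ tubes are disjoint, and each contains $\sim N^2$ points. Let $\Gamma_N$ be the set of triples $(n_1,n_2,n_3)$ such that $n_1$ and $n_2$ lie in the same tube, $n_1^{(1)}<2N\le n_2^{(1)}<3N$, and $n_3=n_1+n_2$. Then $n_3$ lies in that tube too, and $|\Gamma_N|\sim N^5$. The angles within a tube are $O(N^{-1/2})$. Hence
\[
\varpi:=\omega_{n_1}+\omega_{n_2}-\omega_{n_3}=O(1)\qquad\text{on }\Gamma_N .
\]
Our statistic is
\[
G_N=N^{-5/2-\sigma}\sum_{\Gamma_N}a_{n_1}a_{n_2}\overline{a_{n_3}}.
\]
Distinct monomials are orthogonal in $L^2(\vec\mu_s)$. So the $G_N$ are orthogonal and bounded in $L^2(\vec\mu_s)$.

\begin{proposition}\label{PROP:stat}
Let $\bar u(t)=\int u(t,x)\,dx$. There are deterministic functions $k_N$, with $|k_N(t)|+|k_N'(t)|\les e^{-3t/2}$ and $\operatorname{Re}k_N(0)\gtrsim1$, such that
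\[
\Big|G_N(\bu(0))-G_N(\bPsi(0))-\int_0^\infty k_N(t)\,\bar u(-t)\,dt\Big|\lap N^{-1/40}.
\]
\end{proposition}

\begin{proof}
We substitute $a=g+b$ and group the terms by their degree in $b$.

\emph{Step 1: degrees two and three.}
We have $\sum_m\|b\|_{\ell^2(D_m)}^2\lap N$, since $\bw(0)\in\HH^\gamma$. We claim that
\begin{equation}\label{sector}
\max_m\|b\|_{\ell^2(D_m)}\lap N^{1/2-1/40}.
\end{equation}
Each term of $\NN$ is a multiple of $f\Psi^{(j)}$ with $f=w^{3-j}$. By \eqref{prod2}, $f$ is bounded in $L^{7/6}_tH^{1/4}$ on unit time intervals. Split $f$ at frequency $R=N^{1/10}$. Using \eqref{prod1} for the high part, we get
\[
\|\Pi_{D_m}(f\Psi^{(j)})\|_{L^2}\les\|f\|_{H^{1/4}}\Big(R^{3/2}\max_{|k|\le R}\|\Pi_{D_m-k}\Psi^{(j)}\|_{L^2}+N^{2\ka}R^{2\ka-1/4}\|\Psi^{(j)}\|_{\CC^{-\ka}}\Big).
\]
By \eqref{wickvar}, $\max_{m,k}\|\Pi_{D_m-k}\Psi^{(j)}\|_{L^2}\lap N^{-1/2}$. Inserting this in \eqref{bn} proves \eqref{sector}.

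Within each tube, the sum defining $G_N$ is the integral of a product of three trigonometric polynomials. We bound one factor in $L^\infty$ and the other two in $L^2$. A factor built from $g$ is $\lap N$ in $L^\infty$, simultaneously for all $m$. A factor built from $b$ is $O(N\|b\|_{\ell^2(D_m)})$ in $L^\infty$. So the terms of degree two are $\lap N^{-5/2}\cdot N\cdot N=N^{-1/2}$. By \eqref{sector}, the term of degree three is $\lap N^{-1/40}$.

\emph{Step 2: degree one.}
By \eqref{bn}, these terms add up to $\int_0^\infty\int\phi(t)\,\NN(-t)\,dx\,dt$, where
\begin{multline*}
\phi(t)=-N^{-5/2-\sigma}e^{-t/2}\sum_{\Gamma_N}\Big(\jb{n_1}^se^{i\omega_{n_1}t}g_{n_2}\overline{g_{n_3}}\,e_{-n_1}+\jb{n_2}^se^{i\omega_{n_2}t}g_{n_1}\overline{g_{n_3}}\,e_{-n_2}\\
+\jb{n_3}^se^{-i\omega_{n_3}t}g_{n_1}g_{n_2}\,e_{n_3}\Big).
\end{multline*}
This field belongs to the second Wiener chaos and has frequency $\sim N$. With $\Psi$ evaluated at time $-t$, the product formula reads
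\begin{equation}\label{prodf}
\phi\,\Psi^{(j)}=\wk{\phi\Psi^j}+j\,\wk{\psi\Psi^{j-1}}+\binom j2\E[\phi\Psi^{(2)}]\,\Psi^{(j-2)}.
\end{equation}
Here $\psi$ is the field in the first chaos obtained by contracting one factor of $\phi$ with $\Psi$. It also has frequency $\sim N$.

Each frequency occurs in $O(N^2)$ triples of $\Gamma_N$. Using \eqref{cn} for $\psi$, we obtain
\[
\E|\ft\phi(t,n)|^2\les e^{-t}N^{-5+2s+2}\le e^{-t}N^{-2},\qquad\E|\ft\psi(t,n)|^2\les e^{-t}N^{-3}.
\]
Let $\Xi$ be either of the first two terms on the right of \eqref{prodf}. Symmetrisation does not increase the norm of a kernel, so \eqref{wickvar} gives
\[
\E\|\Xi\|_{H^{-4/5}}^2\les e^{-t}N^{-2}\sum_{|n|\sim N}\sum_k\jb k^{-8/5}\jb{k-n}^{-3+2\ka}\les e^{-t}N^{-3/5+2\ka}.
\]
The law of $\Xi$ is invariant under spatial translations. By hypercontractivity and Bernstein's inequality, it follows that $\|\Xi\|_{\CC^{-9/10}}\lap e^{-t/2}N^{-3/10}$.

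On the other hand, for $1\le i\le3$,
\[
\|w^i(\cdot+x_0)-w^i\|_{L^1}\les\|w(\cdot+x_0)-w\|_{L^2}\|w\|_{L^4}^{i-1}\les|x_0|^\gamma\|w\|_{H^\gamma}^i .
\]
So $w^{3-j}$ is bounded in $B^{9/10}_{1,1}$. By duality, the first two terms of \eqref{prodf} contribute $\lap N^{-3/10}$.

The last term of \eqref{prodf} is present for $j=2$ and $j=3$. Its total contribution to $\int\phi\,\NN\,dx$ is
\[
k_N(t)\int(w+\Psi)(-t)\,dx=k_N(t)\,\bar u(-t),\qquad k_N:=3\,\E[\phi\Psi^{(2)}].
\]

\emph{Step 3: the kernel.}
By \eqref{cn},
\[
k_N(t)=-6N^{-5/2-\sigma}\sum_{\Gamma_N}e^{(i\varpi-\frac32)t}\Big(\jb{n_1}^s\mathsf c_{n_2}\overline{\mathsf c_{n_3}}+\jb{n_2}^s\mathsf c_{n_1}\overline{\mathsf c_{n_3}}+\jb{n_3}^s\mathsf c_{n_1}\mathsf c_{n_2}\Big).
\]
The bracket equals
\[
\frac{\jb{n_1}^{1+2s}+\jb{n_2}^{1+2s}-\jb{n_3}^{1+2s}}{(\jb{n_1}\jb{n_2}\jb{n_3})^{1+s}}+O(N^{-3-s}).
\]
We have $\jb{n_3}=\jb{n_1}+\jb{n_2}+O(1)$ and $s>0$. So the fraction is negative, and of size $\sim N^{-2-s}=N^{-5/2+\sigma}$. Since $|\Gamma_N|\sim N^5$ and $\varpi=O(1)$, the stated properties of $k_N$ follow.
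\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:dich} \textup{(ii)}]
Let $\bar G_J=J^{-1}\sum_{j=J+1}^{2J}\operatorname{Re}G_{4^j}$. By orthogonality, $\bar G_J\to0$ in $L^2(\vec\mu_s)$. By the Arzel\`a--Ascoli theorem, the corresponding averages of $\operatorname{Re}k_N$ converge locally uniformly along a subsequence. The limit $k$ is continuous, with $|k(t)|\les e^{-3t/2}$ and $k(0)>0$. By Proposition \ref{PROP:stat}, along this subsequence
\[
\bar G_J(\bu(0))\longrightarrow\mathfrak m:=\int_0^\infty k(t)\,\bar u(-t)\,dt\qquad\text{in }L^1(\Omega).
\]
Along a further subsequence, both convergences hold almost surely. It therefore suffices to show that $\PP(\mathfrak m=0)=0$.

The zero mode solves $\bar u''+\bar u'+\bar u=\sqrt2\,\ft\xi(t,0)-\ft\NN(t,0)$, and $\ft\NN(t,0)$ is adapted and continuous. By (G1) on $[-1,0]$, it is enough to prove the claim when this drift is absent on $[-1,0]$. In that case $\mathfrak m$ is Gaussian conditionally on $\FF_{-1}$, with variance
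\[
2\int_0^1\Big(\int_0^tk(t')\,e^{-(t-t')/2}\,\frac{\sin(\omega_0(t-t'))}{\omega_0}\,dt'\Big)^2dt .
\]
This is positive because $k(0)>0$. Hence the subsequence $\bar G_J$ tends to zero $\vec\mu_s$-almost surely, and to a nonzero limit $\vec\rho_s$-almost surely.
\end{proof}

\end{document}
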